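# On Asymptotic Stability of Breathers in the Discrete Klein–Gordon Equation on $\mathbb Z^d$, $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-site breathers of MacKay and Aubry in weakly coupled Klein–Gordon lattices are asymptotically stable in every dimension $d\ge2$. A solution starting near a breather stays near its orbit and splits into a breather and a free wave. The perturbation is small in $l^2$ for $d\ge3$ and in $l^{4/3}$ for $d=2$. Quadratic and cubic forces are allowed, and all hypotheses are explicit conditions on one uncoupled oscillator. For the $\phi^4$ and sine-Gordon lattices they reduce to the conditions under which the breather is constructed.

## 1. Introduction

We study the long-time behavior of solutions to the discrete Klein–Gordon equation
$$\ddot q(x,t)=\varepsilon\Delta q(x,t)-V'(q(x,t)),\qquad x\in\mathbb Z^d,\quad d\ge2. \tag{1.1}$$
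Here $q$ is real, $\varepsilon>0$ is small, $|x|=|x_1|+\dots+|x_d|$, and $\Delta q(x)=\sum_{|x'-x|=1}(q(x')-q(x))$. The potential satisfies
$$V\in C^\infty(\mathbb R),\qquad V(0)=V'(0)=0,\qquad V''(0)=1. \tag{1.2}$$
Put $L=-\Delta$ and $z=(q,p)$, where $p=\dot q$. Then (1.1) is the Hamiltonian system
$$\dot z=F(z):=(p,\,-\varepsilon Lq-V'(q))$$
in the energy space $l^2$. It is a smooth ordinary differential equation there, and a solution exists as long as its norm stays bounded.

A *breather* is a spatially localized solution $q=Q(\omega t)$, where $Q$ is $2\pi$-periodic and
$$\omega^2\partial_\theta^2Q+\varepsilon LQ+V'(Q)=0. \tag{1.3}$$
MacKay and Aubry [15] obtained breathers by continuation from $\varepsilon=0$. Those concentrated at one site fill a two-dimensional manifold of states $b(\theta,\omega)=(Q,\omega\partial_\theta Q)$. For initial states near this manifold we establish the asymptotics
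$$z(t)=b(\theta(t),\omega_\pm)+W(t)\Phi_\pm+o(1)\quad\text{in }l^2,\qquad t\to\pm\infty, \tag{1.4}$$
where $W(t)$ is the group of the free equation $\ddot q=\varepsilon\Delta q-q$.

Linear stability of these breathers goes back to [1, 16]. Bambusi [2] proved nonlinear stability over times exponentially long in a power of $1/\varepsilon$. Long but finite times for small breathers are treated in [17]. For infinite times, the best result we know is Bambusi's theorem [3]. It gives asymptotic stability for $d=1$ when $V(q)-q^2/2=O(q^8)$, a condition which excludes the $\phi^4$, sine-Gordon and Morse potentials. That paper names this condition as its main limitation, suggests that it can be weakened in higher dimensions, and leaves the required dispersive analysis open. Asymptotic stability of standing waves of discrete Schrödinger equations was proved in [8, 13, 14]. Those equations have a phase symmetry, which (1.1) lacks.

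We remove the vanishing condition in all dimensions $d\ge2$. The breather need not be small, and no spectral property of the linearization is postulated. Our main condition is
$$|V'''(0)\,\bar u|<1/\pi_d .$$
Here $\bar u$ is the mean displacement of the uncoupled oscillator, and $\pi_d$ is Pólya's return probability for the simple random walk on $\mathbb Z^d$. The constant $1/\pi_d$ is sharp for the decay of the linearized dynamics. We do not treat $d=1$, and we claim no rate in (1.4).

The strategy comes from Kopylova [14], who developed the approach of [5, 6] for a linear lattice coupled to one nonlinear oscillator. In that model the resolvent of the linearization is explicit up to a scalar determinant. Its spectral properties can therefore be checked by hand, and then used through symplectic projection, freezing of the coefficients and the method of majorants.

Here every site is nonlinear and the linearization is periodic in time. We show that, after symplectic projection and one averaging step, the breather nevertheless acts as an exactly solvable defect: a Dirichlet condition at the origin and a constant potential $\kappa$ on its neighbors. In dimension two the Dirichlet condition leaves a resonance at the center of the band, and only $\kappa$ removes it. For even potentials $\kappa=O(\varepsilon)$, so we need resolvent bounds with explicit dependence on $\kappa$.

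Several other tools are borrowed. Comparison with the lattice without its central site, with the powers of $\varepsilon$ tracked, is used in [3]. The combination of local smoothing and Strichartz estimates follows [10, 13]. Quadratic terms are removed by a normal form in the spirit of Shatah [18].

Section 2 states the result. Sections 3 and 4 treat the linearized equation, and Section 5 derives the modulation equations. Sections 6 and 7 bound the transversal component, and Section 8 proves (1.4). Appendix A computes the resolvent, and Appendix B contains the estimates for $W(t)$.

## 2. Breathers and statement of the main theorem

We write $\|\cdot\|_s$ for the norm of $l^s$, and $l_\pm$ for the spaces with norms $\|z\|_\pm=\|e^{\pm|x|}z\|_2$. Put
$$S=\{x:|x|=1\},\qquad \mathbb Z^d_*=\mathbb Z^d\setminus\{0\},\qquad \langle t\rangle=1+|t|.$$
Restriction to $\mathbb Z^d_*$ is denoted by $\Pi$. Functions on $\mathbb Z^d_*$ are extended by zero. A bar denotes the mean over $\theta$.

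Fix a nonconstant periodic solution of $\ddot u+V'(u)=0$ with energy $\mathcal E_0$ and minimal period $2\pi/\omega_0$. Nearby orbits are periodic, with frequency $\omega(\mathcal E)$. We impose the conditions of MacKay and Aubry:
$$1/\omega_0\notin\mathbb Z,\qquad \omega'(\mathcal E_0)\ne0. \tag{2.1}$$
The orbits can then be written as $u(\omega t,\omega)$, where $u(\theta,\omega)$ is smooth, and is even and $2\pi$-periodic in $\theta$. Let $u_1$ be the unique $2\pi$-periodic solution of $\omega^2\partial_\theta^2u_1+u_1=u$. Then $\bar u_1=\bar u$ and $u_1\not\equiv0$.

**Lemma 2.1** (cf. [15]). *For $(\omega,\varepsilon)$ near $(\omega_0,0)$, equation (1.3) has a locally unique even $2\pi$-periodic solution $Q$ which equals $u\delta_0$ at $\varepsilon=0$. It is smooth in $(\theta,\omega,\varepsilon)$ in the norm $\|e^{2|x|}\cdot\|_2$, and is invariant under the lattice symmetries fixing the origin. In that norm,*
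$$\Pi Q=\varepsilon u_1 1_S+O(\varepsilon^2), \tag{2.2}$$
*and this expansion may be differentiated in $\theta$ and $\omega$. If $V$ is even and $u(\theta+\pi,\omega_0)=-u(\theta,\omega_0)$, then $Q(\theta+\pi,\omega_0)=-Q(\theta,\omega_0)$.*

**Proof.** The left side of (1.3) is a smooth map from even periodic $C^2$ functions to even periodic continuous functions, both with values in the weighted space. At $\varepsilon=0$ its derivative in $Q$ acts on each site separately.

For $x\ne0$ the derivative is $\omega_0^2\partial_\theta^2+1$, which is invertible by (2.1). For $x=0$ it is $\omega_0^2\partial_\theta^2+V''(u)$, which is Fredholm of index zero. The homogeneous equation has the odd solution $\partial_\theta u$ and the even unbounded solution $\omega_0^{-1}\theta\,\partial_\theta u+\partial_\omega u$. So this operator is invertible too.

The implicit function theorem gives $Q$, and uniqueness gives its symmetries. Smoothness in $\theta$ follows from (1.3). Differentiating (1.3) in $\varepsilon$ at $\varepsilon=0$ gives (2.2). ∎

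Set
$$\mu=V'''(0)\,\bar u(\cdot,\omega_0).$$
Recall that $\pi_2=1$ and $\pi_3\approx0.34$.

**Definition 2.2.** The oscillation satisfies condition $\{SP\}$ if:

1. either $2/\omega_0\notin\mathbb Z$, or $V$ is even and $u(\theta+\pi,\omega_0)=-u(\theta,\omega_0)$;
2. $|\mu|<1/\pi_d$;
3. in the case $d=2$, either $\mu\ne0$, or $V'''(0)=0\ne V''''(0)$.

Throughout the paper,
$$(m,r)=(2,2)\quad\text{if }d\ge3,\qquad (m,r)=(4/3,\,7/5)\quad\text{if }d=2 .$$

**Theorem 2.3.** *Let $d\ge2$, and assume (1.2), (2.1) and $\{SP\}$. For every sufficiently small $\varepsilon>0$ there are $\delta_*,C>0$ with the following property. Suppose that, for some $\theta_0$,*
$$\delta:=\|z(0)-b(\theta_0,\omega_0)\|_m\le\delta_* .$$
*Then the solution of (1.1) is global. There exist $\theta\in C^1(\mathbb R)$, frequencies $\omega_\pm$ and states $\Phi_\pm\in l^2$ such that*
$$\sup_{t\in\mathbb R}\|z(t)-b(\theta(t),\omega_0)\|_2+|\omega_\pm-\omega_0|+\|\Phi_\pm\|_2\le C\delta \tag{2.3}$$
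*and, as $t\to\pm\infty$,*
$$\dot\theta(t)\to\omega_\pm,\qquad \|z(t)-b(\theta(t),\omega_\pm)-W(t)\Phi_\pm\|_2\to0. \tag{2.4}$$

**Corollary 2.4.** *Let $V=q^2/2\pm q^4/4$ or $V=1-\cos q$, and let $d\ge2$. Then Theorem 2.3 applies to every oscillation about $q=0$ with $1/\omega_0\notin\mathbb Z$.*

Indeed, these potentials are even and $V''''(0)\ne0$. The classical formulas for the period as an elliptic integral give $\omega'(\mathcal E)\ne0$.

For the Morse potential $V=(1-e^{-q})^2/2$ we have $\omega=\sqrt{1-2\mathcal E}$ and $e^{u}=\omega^{-2}(1+\sqrt{1-\omega^2}\cos\theta)$. Hence
$$\mu=-3\log\frac{1+\omega_0}{2\omega_0^2}.$$
The theorem thus covers, for example, $0.81\le\omega_0<1$ in every dimension $d\ge2$.

In Sections 3 and 4, constants $C$ do not depend on $\varepsilon$, while constants $C_\varepsilon$ may.

## 3. Linearized evolution

The symplectic form is $\Omega(z,z')=\sum_x(qp'-pq')$. We call $\chi$ *transversal* at $(\theta,\omega)$ if
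$$\Omega(\chi,\partial_\theta b)=\Omega(\chi,\partial_\omega b)=0. \tag{3.1}$$
At $\varepsilon=0$, the values of $\partial_\theta b$ and $\partial_\omega b$ at the origin have determinant $\omega^{-1}d\mathcal E/d\omega\ne0$. Off the origin these two vectors are $O(\varepsilon)$ by (2.2). Therefore $\Omega(\partial_\theta b,\partial_\omega b)\ne0$ for small $\varepsilon$, and (3.1) can be solved for $\chi(0)$:
$$\chi(0)=M(\theta,\omega)w,\quad w=\Pi\chi,\qquad |Mw|+|\partial_\omega Mw|\le C\varepsilon\|w\|_-. \tag{3.2}$$
The linear map $M$ is smooth in $(\theta,\omega)$ and invariant under the lattice symmetries.

Differentiating $\omega\partial_\theta b=F(b)$ gives
$$\omega\partial_\theta^2b=F'(b)\partial_\theta b,\qquad \omega\partial_\theta\partial_\omega b=F'(b)\partial_\omega b-\partial_\theta b .$$
The operator $F'(b)$ is antisymmetric with respect to $\Omega$. Hence every transversal $\chi$ satisfies
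$$\Omega(F'(b)\chi,\tau)+\Omega(\chi,\omega\partial_\theta\tau)=0,\qquad \tau\in\{\partial_\theta b,\partial_\omega b\}. \tag{3.3}$$

Introduce the matrices $J(q,p)=(p,-q)$ and $E(q,p)=(0,q)$, and the Dirichlet operator $L_D=\Pi L$ on $l^2(\mathbb Z^d_*)$. For transversal $\chi$,
$$\Pi F'(b)\chi=\mathbf C(\theta,\omega)w:=Jw-\varepsilon L_DEw+\varepsilon 1_SEMw-(V''(Q)-1)Ew. \tag{3.4}$$
The transversal linearized equation is therefore
$$\dot w=\mathbf C(\omega_0t,\omega_0)w. \tag{3.5}$$

Let $U(\theta)$ be the common value of $V''(Q(\theta,\omega_0))-1$ at the sites of $S$. Define
$$\kappa=\bar U/\varepsilon,\qquad H_\kappa=L_D+\kappa1_S,\qquad A=J-\varepsilon H_\kappa E .$$
By (2.2), $U=\varepsilon V'''(0)u_1+O(\varepsilon^2)$. If $V'''(0)=0$, then $U=\frac12\varepsilon^2V''''(0)u_1^2+O(\varepsilon^3)$. Thus
$$\kappa=\mu+O(\varepsilon),\qquad\text{and}\qquad \kappa=\tfrac12\varepsilon V''''(0)\overline{u_1^2}+O(\varepsilon^2)\quad\text{if }V'''(0)=0. \tag{3.6}$$

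The words *symmetric* and *antisymmetric*, applied to functions on the lattice, refer to the exchange $x_1\leftrightarrow x_2$.

**Proposition 3.1.** *Assume part 1 of $\{SP\}$. There is a smooth periodic real $2\times2$ matrix $Y(\theta)=O(\varepsilon)$ such that $Z=1+Y1_S$ satisfies*
$$\mathbf C(\theta,\omega_0)Z-\omega_0Z'=Z\,(A+B(\theta)),\qquad \|B(\theta)v\|_+\le C\varepsilon^2\|v\|_-. \tag{3.7}$$
*The operator $B$ commutes with the lattice symmetries. If $V'''(0)=0$ and $v$ is antisymmetric, then*
$$\|B(\theta)v\|_+\le C\varepsilon^3\|v\|_-. \tag{3.8}$$

**Proof.** We choose $Y$ to solve
$$\omega_0Y'-[J,Y]=-(U-\bar U)E .$$
For the Fourier coefficients this reads $(ik\omega_0-\operatorname{ad}J)Y_k=-U_kE$ for $k\ne0$. The eigenvalues of $\operatorname{ad}J$ are $0$ and $\pm2i$, so the only possible obstruction is $|k|\omega_0=2$.

The first alternative in part 1 of $\{SP\}$ excludes this equality. Under the second alternative $U$ is $\pi$-periodic, so $U_k=0$ for odd $k$, while even $k$ are nonresonant by (2.1). We put $Y_0=0$, and $Y_k=0$ whenever $U_k=0$. Then $|Y_k|\le C|U_k|/|k|$, and hence $\sup|Y|\le C\sup|U|$.

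Write $\mathbf C=A-(U-\bar U)1_SE+B_1$, where
$$B_1=\varepsilon1_SEM-(V''(Q)-1)1_{|x|\ge2}E .$$
The equation for $Y$ gives the identity in (3.7), with
$$ZB=-\varepsilon[H_\kappa E,Y1_S]-(U-\bar U)EY1_S+B_1Z .$$
The first two terms involve only the sites $|x|\le2$. Also $|Q(x)|\le C\varepsilon^2e^{-2|x|}$ for $|x|\ge2$. Together with (3.2), this proves the bound in (3.7).

If $V'''(0)=0$, then $U,Y=O(\varepsilon^2)$ and $V''(Q)-1=O(Q^2)$. Moreover $MZv=0$ for antisymmetric $v$. This gives (3.8). ∎

## 4. Time decay in continuous spectrum

We write $L^aX$ for $L^a([0,T];X)$. No constant depends on $T$. Put
$$\|y\|_{X_T}=\|y\|_{L^\infty l^2}+\|y\|_{L^3l^{3m}}+\|y\|_{L^rl_-}.$$

**Theorem 4.1.** *Assume $\{SP\}$, and let $\varepsilon>0$ be small. For any continuous function $\theta(t)$, the solutions of*
$$\dot y=(A+B(\theta(t)))y+f+h \tag{4.1}$$
*on $\mathbb Z^d_*$ satisfy*
$$\|y\|_{X_T}\le C_\varepsilon\big(\|y(0)\|_m+\|f\|_{L^rl_+}+\|h\|_{L^1l^m}\big). \tag{4.2}$$
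*The constant does not depend on $\theta(\cdot)$.*

The proof rests on the next two statements, which are proved in Appendices B and A respectively. Note that $W(t)=e^{tA^0}$, where $A^0=J-\varepsilon LE$ acts on the whole lattice.

**Lemma 4.2.** *For small $\varepsilon>0$ and every interval $I$,*
$$\|W(t)y_0\|_{X_T}\le C_\varepsilon\|y_0\|_m, \tag{4.3}$$
$$\Big\|\int_IW(-s)f(s)\,ds\Big\|_2\le C_\varepsilon\|f\|_{L^r(I;l_+)}, \tag{4.4}$$
$$\Big\|\int_0^tW(t-s)f(s)\,ds\Big\|_{L^3l^{3m}}\le C_\varepsilon\|f\|_{L^rl_+}. \tag{4.5}$$

**Proposition 4.3.** *Let $|\kappa|\le\kappa_0<1/\pi_d$, with $\kappa\ne0$ if $d=2$. Then the spectrum of $H_\kappa$ lies in $[0,4d]$. The resolvent $R_\kappa(\lambda)=(H_\kappa-\lambda)^{-1}:l_+\to l_-$ extends continuously to $\operatorname{Im}\lambda\ge0$. With $C=C(d,\kappa_0)$:*

*(i) If $d\ge3$, then $\sup_{\operatorname{Im}\lambda\ge0}\|R_\kappa(\lambda)\|\le C$.*

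*(ii) If $d=2$, then $R_\kappa(\lambda+i0)$ is absolutely continuous on $\mathbb R$, and*
$$\sup_{\operatorname{Im}\lambda\ge0}\|R_\kappa(\lambda)\|+\int_{\mathbb R}\|\partial_\lambda R_\kappa(\lambda+i0)\|\,d\lambda\le \frac C{|\kappa|} .$$
*For the restriction to symmetric functions, the right side can be replaced by $C$.*

Complex conjugation gives the same statements in the lower half-plane.

**Lemma 4.4.** *Under the assumptions of Theorem 4.1,*
$$\Big\|\int_0^te^{(t-s)A}f(s)\,ds\Big\|_{L^rl_-}\le \frac{C\,c_\kappa}{\varepsilon}\|f\|_{L^rl_+}. \tag{4.6}$$
*Here $c_\kappa=1$ if $d\ge3$ or $f$ is symmetric, and $c_\kappa=1/|\kappa|$ otherwise.*

**Proof.** By (3.6) and $\{SP\}$, Proposition 4.3 applies with $\kappa_0$ independent of $\varepsilon$. We may take $f$ bounded and extend it by zero outside $[0,T]$. The group $e^{tA}$ is bounded on $l^2$.

Apply the transform $\int_0^\infty e^{i\tau t}(\cdot)\,dt$ with $\operatorname{Im}\tau>0$. Since $A^2=-(1+\varepsilon H_\kappa)$, the operator in (4.6) becomes multiplication by
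$$\mathcal M(\tau)=(-i\tau-A)^{-1}=\varepsilon^{-1}(A-i\tau)\,R_\kappa\Big(\frac{\tau^2-1}{\varepsilon}\Big).$$
For $|\tau|\ge2$ we use $\|A\|_{l^2\to l^2}\le3/2$, which gives $\|\mathcal M\|\le C|\tau|^{-1}$ and $\|\mathcal M'\|\le C|\tau|^{-2}$. For $|\tau|\le2$ we use Proposition 4.3 and the boundedness of $A$ on $l_-$. Altogether,
$$\sup_{\operatorname{Im}\tau\ge0}\|\mathcal M(\tau)\|_{l_+\to l_-}\le Cc_\kappa/\varepsilon .$$
Now let $\operatorname{Im}\tau\downarrow0$ and use Plancherel's theorem. The operator is the Fourier multiplier given by the boundary value of $\mathcal M$, and (4.6) follows for $d\ge3$.

Let $d=2$. The map $\tau\mapsto(\tau^2-1)/\varepsilon$ is monotone on each half-axis, so it preserves total variation there. Hence $\int_{\mathbb R}\|\mathcal M'\|\,d\tau\le Cc_\kappa/\varepsilon$. Write
$$\mathcal M(\tau)=\int_{\mathbb R}\mathcal M'(\sigma)1_{\tau>\sigma}\,d\sigma .$$
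By M. Riesz's theorem, the multipliers $1_{\tau>\sigma}$ are uniformly bounded on Hilbert-space-valued $L^r$. Minkowski's inequality gives (4.6). ∎

**Proof of Theorem 4.1.** Denote the sum in parentheses in (4.2) by $\mathcal D$. By (4.3) and Minkowski's inequality,
$$y^0(t)=W(t)y(0)+\int_0^tW(t-s)h(s)\,ds$$
satisfies $\|y^0\|_{X_T}\le C_\varepsilon\mathcal D$. The difference $y^1=y-\Pi y^0$ has zero initial data and solves
$$\dot y^1=Ay^1+By+f+(A\Pi-\Pi A^0)y^0 .$$
The last term is supported on $S$ and is bounded by $C\|y^0\|_-$. By Lemma 4.4,
$$\|y\|_{L^rl_-}\le C_\varepsilon\mathcal D+Cc_\kappa\varepsilon^{-1}\|By\|_{L^rl_+}. \tag{4.7}$$

For $d=2$ we treat the symmetric and antisymmetric parts of (4.1) separately, as they are not coupled. There are three cases.

- If $d\ge3$, or if $y$ is symmetric, then $c_\kappa=1$ and we use (3.7).
- If $d=2$, $y$ is antisymmetric and $\mu\ne0$, then $c_\kappa\le2/|\mu|$ and we again use (3.7).
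- If $d=2$, $y$ is antisymmetric and $V'''(0)=0\ne V''''(0)$, then $c_\kappa\le C/\varepsilon$ by (3.6), and we use (3.8).

In each case the last term of (4.7) is at most $C\varepsilon\|y\|_{L^rl_-}$. This norm is finite because $T<\infty$. So for small $\varepsilon$ we get $\|y\|_{L^rl_-}\le C_\varepsilon\mathcal D$.

Finally, $y$ extended by zero solves
$$\dot y=A^0y+f_1+h,\qquad f_1=(A-A^0)y+By+f, \tag{4.8}$$
and $\|f_1\|_+\le C\|y\|_-+\|f\|_+$. The other two norms in (4.2) are now bounded by (4.4) and (4.5). ∎

Theorem 4.1 and time reversal show that, under $\{SP\}$, the solutions of (3.5) with finitely supported data tend weakly to zero in $l^2$ as $t\to\pm\infty$. This fails beyond the threshold $1/\pi_d$.

**Proposition 4.5.** *Assume (1.2), (2.1), $2/\omega_0\notin\mathbb Z$ and $|\mu|>1/\pi_d$. For small $\varepsilon>0$, some solution of (3.5) with finitely supported data fails to tend weakly to zero in at least one time direction.*

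The proof is given in A.4.

## 5. Modulation equations

From now on a small $\varepsilon$ is fixed, and constants may depend on it. We represent the solution as
$$z=b(\theta,\omega)+\chi,\qquad \chi=w+\delta_0M(\theta,\omega)w,\qquad w\in l^2(\mathbb Z^d_*). \tag{5.1}$$

Since $\Omega(\partial_\theta b,\partial_\omega b)\ne0$, the space $l^2$ is the direct sum of the tangent plane and the transversal subspace. So the map $(\theta,\omega,w)\mapsto z$ is a local diffeomorphism at each point $(\theta,\omega_0,0)$. It is injective on the circle formed by these points, because the value of $b(\cdot,\omega_0)$ at the origin is $C^1$-close to an embedded curve. By compactness, for some $\delta_1>0$ it is a diffeomorphism from
$$\{\theta\in\mathbb R/2\pi\mathbb Z,\ \ |\omega-\omega_0|+\|w\|_2<\delta_1\}$$
onto a neighborhood $\mathcal O$ of the orbit. While $z(t)\in\mathcal O$, the coordinates are $C^1$ in $t$. We lift $\theta(t)$ to $\mathbb R$ and put $\dot\gamma=\dot\theta-\omega$.

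**Lemma 5.1.** *If $\delta_1$ is small and $z(t)\in\mathcal O$, then*
$$\dot\chi=F'(b)\chi+\mathbf N-\dot\gamma\,\partial_\theta b-\dot\omega\,\partial_\omega b,\qquad \mathbf N=F(b+\chi)-F(b)-F'(b)\chi, \tag{5.2}$$
*and*
$$|\dot\gamma|+|\dot\omega|\le C\|w\|_-^2. \tag{5.3}$$

**Proof.** Substitution gives (5.2). Differentiate the identities (3.1) in $t$. The linear terms cancel by (3.3). For $\tau=\partial_\theta b$ and $\tau=\partial_\omega b$ we are left with
$$\dot\gamma\big[\Omega(\partial_\theta b,\tau)-\Omega(\chi,\partial_\theta\tau)\big]+\dot\omega\big[\Omega(\partial_\omega b,\tau)-\Omega(\chi,\partial_\omega\tau)\big]=\Omega(\mathbf N,\tau).$$
The matrix of this system has a bounded inverse for small $\chi$. Since $|\mathbf N(x)|\le C|\chi(x)|^2$ and $|\tau(x)|\le Ce^{-2|x|}$, the right side is $O(\|w\|_-^2)$. ∎

## 6. Time decay for the transversal dynamics

Let $z(0)$ be as in Theorem 2.3. The coordinates are Lipschitz near the orbit and $m\le2$. Hence, for a suitable lift, $|\theta(0)-\theta_0|+|\omega(0)-\omega_0|\le C\delta$. Since $b$ is smooth with values in $l^1$, we obtain
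$$|\omega(0)-\omega_0|+\|w(0)\|_m\le C\delta. \tag{6.1}$$
Define the majorant
$$N(T)=\sup_{0\le t\le T}|\omega(t)-\omega_0|+\|w\|_{X_T}.$$

**Theorem 6.1.** *Under the assumptions of Theorem 2.3, the solution exists and stays in $\mathcal O$ for all $t\ge0$. Moreover, $N(T)\le C\delta$ for every $T$.*

## 7. Proof of transversal decay

### 7.1. Inductive argument

**Proposition 7.1.** *There are $\delta_2,C_1>0$, independent of $T$, with the following property. If $z(t)\in\mathcal O$ on $[0,T]$ and $N(T)\le\delta_2$, then*
$$N(T)\le C_1\big(\delta+N(T)^2\big).$$

This implies Theorem 6.1. Indeed, let $[0,T_*)$ be the maximal interval on which the solution exists and lies in $\mathcal O$. The function $N$ is continuous. By (6.1) we may enlarge $C_1$ so that $N(0)\le C_1\delta$. For small $\delta$, continuity then gives $N(T)\le2C_1\delta$ for all $T<T_*$.

The coordinates have bounded time derivatives by Lemma 5.1. If $T_*$ were finite, they would converge to an interior point of the coordinate domain, and the solution could be continued in $\mathcal O$. Hence $T_*=\infty$.

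In the rest of this section $N=N(T)$ is small and $0\le t\le T$.

### 7.2. Frozen equation

We freeze the frequency at $\omega_0$. The phase need not be frozen, since Theorem 4.1 allows an arbitrary function $\theta(t)$.

For $w=(w_q,w_p)$ put $n(w)=(0,\,w_q-V'(w_q))$. By Taylor's formula, for $x\ne0$,
$$|\mathbf N(x)-n(w)(x)|\le w_q^2\int_0^1|V'''(Q+sw_q)-V'''(sw_q)|\,ds\le Ce^{-2|x|}|w(x)|^2 .$$
By (3.2), (3.4) and Lemma 2.1,
$$\|(\mathbf C(\theta,\omega)-\mathbf C(\theta,\omega_0))w\|_+\le C|\omega-\omega_0|\,\|w\|_- .$$
We apply $\Pi$ to (5.2) and use (5.3). This gives
$$\dot w=\mathbf C(\theta,\omega_0)w+n(w)+\rho_1,\qquad \|\rho_1\|_+\le CN\|w\|_- .$$

Now set $w=Z(\theta(t))v$. The terms $(\dot\theta-\omega_0)Z^{-1}Z'v$ and $Z^{-1}n(Zv)-n(v)$ are supported on $S$ and bounded by $CN\|v\|_-$. Hence (3.7) yields
$$\dot v=(A+B(\theta))v+n(v)+\rho_2,\qquad \|\rho_2\|_+\le CN\|v\|_-. \tag{7.1}$$

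### 7.3. Removal of the quadratic term

Write $n(v)=n_2(v,v)+n_3(v)$, where
$$n_2(v,v')=\big(0,-\tfrac12V'''(0)v_qv'_q\big),\qquad |n_3(v)(x)|\le C|v(x)|^3 .$$

**Lemma 7.2.** *For small $\varepsilon$ there is a bilinear map $\mathcal T$ on functions on $\mathbb Z^d_*$ such that*
$$\mathcal T(Av,v')+\mathcal T(v,Av')-A\mathcal T(v,v')=n_2(v,v'). \tag{7.2}$$
*It satisfies*
$$\|\mathcal T(v,v')\|_s\le C\|v\|_{s_1}\|v'\|_{s_2}\quad\text{for }\ \frac1s=\frac1{s_1}+\frac1{s_2}\le1,$$
$$\|\mathcal T(v,v')\|_\pm+\|\mathcal T(v',v)\|_\pm\le C\|v\|_\infty\|v'\|_\pm .$$

**Proof.** Consider families of bilinear maps $t_{\alpha\beta}(x):\mathbb R^2\times\mathbb R^2\to\mathbb R^2$, where $\alpha,\beta\in\mathbb Z^d$ and $x\ne0$. Those with finite norm
$$\sum_{\alpha,\beta}e^{|\alpha|+|\beta|}\sup_x|t_{\alpha\beta}(x)|$$
form a Banach space. Each such family defines
$$\mathcal T(v,v')(x)=\sum_{\alpha,\beta}t_{\alpha\beta}(x)\big[v(x+\alpha),v'(x+\beta)\big],$$
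and the stated bounds follow from Hölder's inequality.

If $A$ is replaced by $J$, the left side of (7.2) acts on every coefficient by one and the same linear map. Its eigenvalues are $i(\pm1\pm1\pm1)\ne0$, so it is invertible on the Banach space.

The operator $H_\kappa$ is a finite sum of shifts of length at most one, with coefficients bounded uniformly in $\varepsilon$. Thus $A-J$ contributes an operator of norm $O(\varepsilon)$ on this space. A Neumann series solves (7.2). ∎

### 7.4. Proof of Proposition 7.1

Put $y=v-\mathcal T(v,v)$. By Lemma 7.2 and the smallness of $N$, the norms of $y(t)$, $v(t)$ and $w(t)$ are comparable in each of $l^2$, $l^{3m}$ and $l_-$. Also $\|y(0)\|_m\le C\delta$ by (6.1).

By (7.1) and (7.2), $y$ solves (4.1) with
$$f=\rho_2+B\mathcal T(v,v)-\mathcal T(Bv+\rho_2,v)-\mathcal T(v,Bv+\rho_2),$$
$$h=n_3(v)-\mathcal T(n(v),v)-\mathcal T(v,n(v)).$$
Lemma 7.2 gives $\|f\|_+\le CN\|v\|_-$ and $\|h\|_m\le C\|v\|_{3m}^3$. Therefore
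$$\|f\|_{L^rl_+}\le CN^2,\qquad \|h\|_{L^1l^m}\le CN^3. \tag{7.3}$$
Theorem 4.1 now implies $\|w\|_{X_T}\le C(\delta+N^2)$. Since $r\le2$, (5.3) also gives
$$\int_0^T|\dot\omega|\,dt\le C\|w\|_{L^\infty l^2}^{2-r}\|w\|_{L^rl_-}^r\le CN^2. \tag{7.4}$$
Together with (6.1), these two bounds prove the proposition. ∎

## 8. Breather asymptotics

We now prove Theorem 2.3. By Theorem 6.1 and (7.4), $\omega(t)$ tends to a limit $\omega_+$ with $|\omega_+-\omega_0|\le C\delta$.

The function $y$ satisfies (4.8) on $[0,\infty)$. By Theorem 6.1 and (7.3), we have $f_1\in L^r([0,\infty);l_+)$ and $h\in L^1([0,\infty);l^2)$, with norms $O(\delta)$. By (4.4), the integral in
$$\Phi_+=y(0)+\int_0^\infty W(-s)\big(f_1(s)+h(s)\big)\,ds$$
converges in $l^2$, and $\|\Phi_+\|_2\le C\delta$. Since $W(t)$ is uniformly bounded on $l^2$,
$$\|y(t)-W(t)\Phi_+\|_2\to0 .$$

The decay estimate (B.2) and the density of $l^1$ in $l^2$ give $\|W(t)\Phi_+\|_\infty\to0$. Thus $y$, $v$ and $w$ tend to zero in $l^\infty$, and so in $l_-$. It follows that
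$$\|\chi-y\|_2\le|Mw|+\|(Z-1)v\|_2+C\|v\|_\infty\|v\|_2\to0 .$$
By (5.3), $\dot\theta\to\omega_+$. Finally, $b$ is Lipschitz in $\omega$ with values in $l^2$, uniformly in $\theta$. This proves (2.3) and (2.4) for positive times.

The reflection $(q,p,t)\mapsto(q,-p,-t)$ preserves (1.1) and transversality, and it sends $b(\theta,\omega)$ to $b(-\theta,\omega)$. This gives the result for negative times. ∎

## Appendix A. The resolvent

We use the bilinear pairing $\langle f,g\rangle=\sum fg$ and write $(f\otimes g)h=f\langle g,h\rangle$. Values at real $\lambda$ are limits from the upper half-plane.

### A.1. Calculation of the kernel

For $\operatorname{Im}\lambda>0$, the free resolvent is
$$R(\lambda)=(L-\lambda)^{-1}=i\int_0^\infty e^{i\lambda s}e^{-isL}\,ds .$$
The convolution kernel of $e^{-isL}$ is a product of Bessel functions:
$$e^{-isL}(x)=e^{-2dis}\prod_{k=1}^di^{x_k}J_{x_k}(2s). \tag{A.1}$$
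Stationary phase gives, for $s\ge1$ and some fixed $n_0$,
$$i^nJ_n(2s)=(4\pi s)^{-1/2}\big(e^{2is-i\pi/4}+(-1)^ne^{-2is+i\pi/4}\big)+O\big(\langle n\rangle^{n_0}s^{-3/2}\big).$$
For $d\ge3$ it follows that $R(\lambda):l_+\to l_-$ is continuous on $\operatorname{Im}\lambda\ge0$.

For $d=2$ put
$$\varphi_0=1,\qquad \varphi_4=\frac{(-1)^{x_1}+(-1)^{x_2}}2,\qquad \varphi_8=(-1)^{|x|},\qquad \psi=\frac{(-1)^{x_1}-(-1)^{x_2}}2 .$$
Let $\ell(\lambda)=\int_1^\infty e^{i\lambda s}s^{-1}ds$. This function equals $-\log\lambda$ plus an entire function. Multiplying the two Bessel expansions, we find
$$R(\lambda)=\frac{\ell(\lambda)}{4\pi}\varphi_0\otimes\varphi_0+\frac{i\ell(\lambda-4)}{2\pi}\big(\varphi_4\otimes\varphi_4+\psi\otimes\psi\big)-\frac{\ell(\lambda-8)}{4\pi}\varphi_8\otimes\varphi_8+\widetilde R(\lambda). \tag{A.2}$$
Here $\widetilde R$ is the Fourier–Laplace transform of a function which is $O(\langle s\rangle^{-2})$ in the Hilbert–Schmidt norm from $l_+$ to $l_-$. So $\widetilde R$ is continuous on $\operatorname{Im}\lambda\ge0$ and belongs to $H^1$ on the real axis. We call $0,4,8$ the *thresholds*. The logarithmic singularities in (A.2) are well known; see [11].

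Return to general $d\ge2$. Let $G=R(\lambda)\delta_0$. Write $G_0$ for its value at the origin and $G_1$ for its common value on $S$. With $\nu=1-\lambda/2d$, the equation for $G$ at the origin gives
$$G_1=\nu G_0-\frac1{2d}.$$

Choose a real orthonormal basis $a_1,\dots,a_{2d-1}$ of the functions on $S$ with zero sum. We take $a_k=(\delta_{e_k}-\delta_{-e_k})/\sqrt2$ for $k\le d$, and take the others even under $x\mapsto-x$. For $x,x'\in S$, the kernel of $R$ depends only on whether $x'=x$, $x'=-x$ or $x'\perp x$. Therefore
$$(Ra_j)(0)=0,\qquad (Ra_j)|_S=g_ja_j,\qquad g_j=\langle Ra_j,a_j\rangle .$$
Define the determinants
$$D_0=G_0+\kappa G_1=(1+\kappa\nu)G_0-\frac\kappa{2d},\qquad D_j=1+\kappa g_j\quad(1\le j\le 2d-1).$$

**Lemma A.1.** *For $\operatorname{Im}\lambda>0$ the determinants do not vanish, and on $\mathbb Z^d_*$*
$$R_\kappa=R-\frac{1+\kappa\nu}{D_0}\,G\otimes G-\sum_{j=1}^{2d-1}\frac\kappa{D_j}\,Ra_j\otimes Ra_j. \tag{A.3}$$

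**Proof.** Every function $\phi$ on $\mathbb Z^d$ satisfies
$$(H_\kappa-\lambda)\Pi\phi=\Pi(L-\lambda)\phi+(\phi(0)+\kappa\phi)1_S .$$
In particular,
$$(H_\kappa-\lambda)\Pi G=D_01_S. \tag{A.4}$$
Since $\Pi G\ne0$ and $H_\kappa$ is self-adjoint, $D_0\ne0$. Since $\operatorname{Im}g_j>0$, also $D_j\ne0$.

Let $f(0)=0$, and take $\phi=Rf-c_0G-\sum_jc_jRa_j$. Then $\Pi\phi=R_\kappa f$ exactly when
$$(\phi(0)+\kappa\phi)1_S=\sum_jc_ja_j .$$
Pairing with $a_j$ gives $D_jc_j=\kappa\langle Ra_j,f\rangle$. Because $f(0)=0$, the mean of $Rf$ over $S$ is $\nu(Rf)(0)=\nu\langle G,f\rangle$. So taking the mean over $S$ gives $D_0c_0=(1+\kappa\nu)\langle G,f\rangle$. ∎

### A.2. The poles of the resolvent

**Lemma A.2.** *Let $|\kappa|<1/\pi_d$. Then the spectrum of $H_\kappa$ lies in $[0,4d]$. Moreover, $D_0\ne0$ at every real point to which $G_0$ extends continuously, and $D_j\ne0$ at every real point to which $g_j$ extends continuously.*

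**Proof.** *Inside the band.* Let $0<\lambda<4d$. The symbol of $L$ is $\hat L(\xi)=2d-2\sum\cos\xi_k$. Consider the points of the level set $\hat L=\lambda$ at which all $\sin\xi_k\ne0$. They are regular points, and their cosines fill a nonempty open part of the hyperplane $\sum c_k=d-\lambda/2$.

The Fourier transform of $a_j$ is either a multiple of $\sin\xi_j$, or has the form $\sum\alpha_k\cos\xi_k$ with $\alpha\ne0$ and $\sum\alpha_k=0$. In both cases it is nonzero at one of these points. The same is true for $\delta_0$.

For any of these functions $a$ and for $\eta>0$, the number $\operatorname{Im}\langle R(\lambda+i\eta)a,a\rangle$ is the integral of $|\hat a|^2$ against a positive Poisson kernel. A neighborhood of the chosen point contributes a positive limit as $\eta\downarrow0$. Hence $\operatorname{Im}G_0>0$ and $\operatorname{Im}g_j>0$.

This gives $D_j\ne0$, and $D_0\ne0$ if $1+\kappa\nu\ne0$. If $1+\kappa\nu=0$, then $D_0=-\kappa/2d\ne0$.

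*Below the band.* Let $\lambda<0$, so that $\nu>1$ and $G_0>0$. Let $\tau_0$ be the first time at which the simple random walk started on $S$ visits the origin. The Neumann series for $R$ and the strong Markov property give
$$G_1/G_0=\mathbb E\,\nu^{-\tau_0}. \tag{A.5}$$
This ratio increases continuously from $0$ to $\pi_d$ as $\lambda$ runs over $(-\infty,0)$. Hence $D_0\ge(1-|\kappa|\pi_d)G_0$.

For $x\ne0$ let $P(x)>0$ be the probability that the walk started at $x$ ever visits the origin. Then $L_DP=1_S$, and $P=\pi_d$ on $S$. For real $\phi$ on $\mathbb Z^d_*$, apply the inequality
$$2\phi(x)\phi(x')\le\phi(x)^2\frac{P(x')}{P(x)}+\phi(x')^2\frac{P(x)}{P(x')}$$
on every edge of $\mathbb Z^d_*$. We get
$$\langle L_D\phi,\phi\rangle\ge\sum_{x\ne0}\phi^2\,\frac{L_DP}P=\frac1{\pi_d}\sum_{x\in S}\phi(x)^2. \tag{A.6}$$
Thus $H_\kappa\ge0$. Taking $\phi=Ra_j$ in (A.6) gives
$$g_j=\langle(L-\lambda)\phi,\phi\rangle\ge g_j^2/\pi_d .$$
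So $0\le g_j\le\pi_d$, and $D_j\ge1-|\kappa|\pi_d$. Since $G_0$ increases with $\lambda$, both lower bounds remain positive at $\lambda=0$.

*Above the band.* Conjugation by $(-1)^{|x|}$ sends $L$ to $4d-L$ and $H_\kappa$ to $4d-H_{-\kappa}$. This reduces $\lambda\ge4d$ to the previous case. ∎

### A.3. Proof of Proposition 4.3

For $|\lambda|\ge4d+1$, the spectral theorem gives $\|R_\kappa\|\le C|\lambda|^{-1}$ and $\|\partial_\lambda R_\kappa\|\le C|\lambda|^{-2}$. It remains to consider the closed half-disc $|\lambda|\le4d+1$, $\operatorname{Im}\lambda\ge0$.

If $d\ge3$, the determinants are continuous and nonzero on a compact set of $(\lambda,\kappa)$. So (A.3) proves (i).

Let $d=2$. We cover the half-disc by three small half-discs centered at the thresholds and a compact remainder which avoids the thresholds. We call a function *regular* on one of these sets if:

- it is continuous there, and absolutely continuous on the real part of the set;
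- its supremum, and the $L^1$ norm of its derivative on the real part, are bounded uniformly for $0<|\kappa|\le\kappa_0$.

Sums and products of regular functions are regular. So is the reciprocal of a regular scalar function which is uniformly separated from zero. By (A.2), (A.3) and Lemma A.2, $R_\kappa$ is regular on the remainder.

Take $a_3=\frac12\psi1_S$, so that $\langle\psi,a_3\rangle=2$. Each $\varphi_k$ is constant on $S$, and $\psi$ is orthogonal to $a_1$ and $a_2$. By (A.2), $Ra_1$ and $Ra_2$ are regular near all thresholds, and $Ra_3$ is regular near $0$ and $8$. The corresponding terms of (A.3) are regular there by Lemma A.2.

Since $\varphi_k(0)=1$ and $\psi(0)=0$, near the threshold $k$ we can rewrite (A.2) as
$$R=G_0\,\varphi_k\otimes\varphi_k+1_{\{k=4\}}G_0\,\psi\otimes\psi+\text{regular}. \tag{A.7}$$
We combine its two singular terms with the remaining terms of (A.3).

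*The term with $\varphi_k$.* Since $|\nu|\le1$ at the thresholds and $\kappa_0<1$, the function $1+\kappa\nu$ is separated from zero nearby. Put
$$\beta=\frac{\kappa}{4(1+\kappa\nu)},\qquad \Gamma=G_0-\beta=\frac{D_0}{1+\kappa\nu}.$$
Then $G=\Gamma\varphi_k+\eta$ with $\eta$ regular, and
$$G_0\,\varphi_k\otimes\varphi_k-\frac{G\otimes G}\Gamma=\beta\,\varphi_k\otimes\varphi_k-\varphi_k\otimes\eta-\eta\otimes\varphi_k-\frac{\eta\otimes\eta}\Gamma .$$
Here $\Gamma=c_k\log(\lambda-k)+\text{regular}$, with $c_k\ne0$. On a small enough half-disc, $|\Gamma|\ge c\log(1/|\lambda-k|)\ge1$. The function $|\lambda-k|^{-1}\log^{-2}|\lambda-k|$ is integrable near $k$, so $1/\Gamma$ is regular. Hence the whole expression is regular.

*The term with $\psi$.* Near $\lambda=4$ we have $G_0=g_3/4+\text{regular}$, and $Ra_3=\frac12g_3\psi+\zeta$ with $\zeta$ regular. Using $\kappa g_3/D_3=1-1/D_3$, we obtain
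$$\begin{aligned}G_0\,\psi\otimes\psi-\frac\kappa{D_3}Ra_3\otimes Ra_3={}&\frac1{4\kappa}\Big(1-\frac1{D_3}\Big)\psi\otimes\psi\\&-\frac12\Big(1-\frac1{D_3}\Big)(\psi\otimes\zeta+\zeta\otimes\psi)-\frac\kappa{D_3}\zeta\otimes\zeta+\text{regular}.\end{aligned} \tag{A.8}$$

We claim that $1/D_3$ is regular. By (A.2),
$$g_3=\frac{2i}\pi\log\frac1{|\lambda-4|}+O(1).$$
The leading coefficient is imaginary, so $\operatorname{Im}g_3\ge|g_3|/2$ on a small half-disc independent of $\kappa$. There $|D_3|\ge|\kappa g_3|/2$ and also $|D_3|\ge1-|\kappa g_3|$. Consequently
$$|D_3|\ge c\Big(1+|\kappa|\log\frac1{|\lambda-4|}\Big).$$
Thus $1/D_3$ is uniformly bounded and, for $\kappa\ne0$, continuous at $4$. Its derivative satisfies
$$\int\Big|\partial_\lambda\frac1{D_3}\Big|\,d\lambda\le C+C\int_0^1\frac{|\kappa|\,ds}{s\,(1+|\kappa|\log(1/s))^2}\le C .$$
This proves the claim.

So the first term on the right of (A.8) is $1/\kappa$ times a regular function, and the other terms are regular. The first term vanishes on symmetric functions, because $\psi$ is antisymmetric. This proves (ii). ∎

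### A.4. Proof of Proposition 4.5

If $\mu<-1/\pi_d$, then by (A.5) the determinant $D_0$ with $\kappa=\mu$ has a zero $\lambda_*<0$. By (A.4), $\lambda_*$ is an eigenvalue of $H_\mu$. If $\mu>1/\pi_d$, conjugation by $(-1)^{|x|}$ gives an eigenvalue $\lambda_*>4d$. In both cases it is isolated and has finite multiplicity.

Let $T_0=2\pi/\omega_0$. The operator $e^{T_0A}$ is unitary in the energy norm of $A$, which is equivalent to the $l^2$ norm uniformly in $\varepsilon$. Its spectrum consists of the points
$$e^{\pm iT_0\sqrt{1+\varepsilon\lambda}}=e^{\pm iT_0}\big(1\pm\tfrac i2T_0\varepsilon\lambda+O(\varepsilon^2)\big),\qquad \lambda\in\operatorname{spec}H_\kappa .$$
We have $\kappa=\mu+O(\varepsilon)$, and $e^{iT_0}\ne e^{-iT_0}$ because $2/\omega_0\notin\mathbb Z$. For a small fixed $c$, the circle of radius $c\varepsilon$ about $e^{iT_0}(1+\frac i2T_0\varepsilon\lambda_*)$ therefore stays at distance at least $c\varepsilon/2$ from the spectrum. Its Riesz projection has finite positive rank.

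By (3.7), the monodromy operator $\mathcal U$ of $\dot v=(A+B(\omega_0t))v$ is $e^{T_0A}+O(\varepsilon^2)$. So its Riesz projection $\mathcal P$ for the same circle has the same rank.

Choose a real finitely supported $v_0$ with $\mathcal Pv_0\ne0$. If $\mathcal U^kv_0$ tended weakly to zero as $k\to\pm\infty$, then $\mathcal U^k\mathcal Pv_0$ would tend to zero in both directions. This is impossible for an invertible map of a finite-dimensional space. Hence $w=Zv$ is the required solution. ∎

## Appendix B. The free evolution

We prove Lemma 4.2. Constants here may depend on $\varepsilon$. Put $\Lambda=\sqrt{1+\varepsilon L}$. For small $\varepsilon$, the binomial series shows that $\Lambda^{\pm1}$ are bounded on all $l^s$ and on $l_\pm$. The entries of $W(t)$ are $\cos t\Lambda$, $\Lambda^{-1}\sin t\Lambda$ and $-\Lambda\sin t\Lambda$. It therefore suffices to estimate $e^{-it\Lambda}$. Let $K(t,x)$ be its convolution kernel.

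### B.1. Bounds for the kernel

We claim that
$$\|e^{-it\Lambda}\|_{l_+\to l_-}\le C\langle t\rangle^{-d/2}, \tag{B.1}$$
$$|K(t,x)|\le C\langle t\rangle^{-3/4}\quad(d=2),\qquad |K(t,x)|\le C\langle t\rangle^{-1}\quad(d\ge3), \tag{B.2}$$
$$\sup_x\|K(\cdot,x)\|_{L^a(\mathbb R)}<\infty\qquad(d=2,\ 1<a\le2). \tag{B.3}$$

The critical points of $(1+\varepsilon\hat L(\xi))^{1/2}$ are nondegenerate. Stationary phase with amplitude $e^{ix\cdot\xi}$ bounds $|K(t,x)|$ by $\langle t\rangle^{-d/2}$ times a polynomial in $|x|$. This proves (B.1).

For $d=2$, (B.2) is the theorem of Borovyk and Goldberg [4], which holds for all positive values of the mass and the coupling constants. For $d\ge3$, sharper rates are given in [9, 19]. We include a short proof of the weaker bound for our coupling. The reduction to a product of one-dimensional factors also appears in [19].

We use the classical estimate
$$|J_n(s)|\le C\langle s\rangle^{-1/4}\big\langle|s|-|n|\big\rangle^{-1/4}. \tag{B.4}$$
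For completeness, here is its proof. It suffices to take $s\ge1$ and $n\ge0$. Apply van der Corput's lemma to the phase $s\sin\xi-n\xi$ on $[0,\pi]$. This always gives the bound $Cs^{-1/3}$. Suppose that $D=|s-n|\ge1$. The first derivative has modulus at least $D/2$ where $\xi\ge2\pi/3$ or $s(1-\cos\xi)\le D/2$. Elsewhere the second derivative has modulus at least $\sqrt{sD}/2$. This gives the bound $C(D^{-1}+(sD)^{-1/4})$. Since $\min(s^{-1/3},D^{-1})\le(sD)^{-1/4}$, (B.4) follows.

Let $d\ge3$ and $t\ge1$. Take $\vartheta\in C_0^\infty((-1,4d+1))$ equal to $1$ on $[0,4d]$, and write
$$\vartheta(\lambda)e^{-it\sqrt{1+\varepsilon\lambda}}=\int k_t(s)e^{-is\lambda}\,ds .$$
Van der Corput's lemma gives $|k_t(s)|\le Ct^{-1/2}$. Integration by parts gives $|k_t(s)|\le C(t+|s|)^{-3}$ outside an interval $c_1t\le s\le c_2t$ with $c_1>0$. By (A.1), (B.4), Hölder's inequality and $|J_n|\le1$,
$$|K(t,x)|\le Ct^{-2}+Ct^{-1/2}\sup_n\int_{c_1t}^{c_2t}|J_n(2s)|^3ds\le Ct^{-1}.$$
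This proves (B.2).

Let $d=2$ and $0\le\beta<1/2$. By (B.4) and Hölder's inequality,
$$\sup_n\int\langle s\rangle^{2\beta}J_n(2s)^4\,ds\le C\sup_n\int\langle s\rangle^{2\beta-1}\big\langle2|s|-|n|\big\rangle^{-1}ds<\infty .$$
Write $e^{-isL}(x)=\int_0^8e^{-is\lambda}\sigma_x(\lambda)\,d\lambda$. By (A.1), the Cauchy–Schwarz inequality and Plancherel's theorem, the densities $\sigma_x$ are bounded in $H^\beta(\mathbb R)$ uniformly in $x$. Next,
$$K(t,x)=\int_{\tau>0}e^{-it\tau}\,\sigma_x\Big(\frac{\tau^2-1}\varepsilon\Big)\frac{2\tau}\varepsilon\,d\tau .$$
A smooth change of variable and multiplication by a smooth function preserve $H^\beta$ for functions supported in a fixed compact set. So $\langle t\rangle^\beta K(t,x)$ is bounded in $L^2(dt)$ uniformly in $x$. Hölder's inequality, with $\beta>1/a-1/2$, gives (B.3).

### B.2. Proof of Lemma 4.2

By (B.1) and Young's inequality,
$$\Big\|\int e^{is\Lambda}f(s)\,ds\Big\|_2^2\le C\iint\frac{\|f(s)\|_+\|f(s')\|_+}{\langle s-s'\rangle^{d/2}}\,ds\,ds'\le C\|f\|_{L^{r_1}l_+}^2. \tag{B.5}$$
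Here $r_1=2$ if $d\ge3$, and $r_1\in(1,2)$ is arbitrary if $d=2$. This proves (4.4). By duality,
$$\|e^{-it\Lambda}y_0\|_{L^{r_1'}l_-}\le C\|y_0\|_2. \tag{B.6}$$
The $L^\infty l^2$ part of (4.3) follows from unitarity and $m\le2$.

*The case $d\ge3$.* By [12], a unitary group on $l^2$ whose $l^1\to l^\infty$ norm is $O(|t|^{-1})$ maps $l^2$ into $L^3l^6$. With (B.2) and (B.6), this gives (4.3). Combined with (B.5), it shows that
$$f\mapsto\int e^{-i(t-s)\Lambda}f(s)\,ds$$
is bounded from $L^2l_+$ to $L^3l^6$. The Christ–Kiselev lemma [7] says that such a bound survives restriction of the integral to $s<t$ when the time exponent of the target exceeds that of the source. Since $3>2$, (4.5) follows.

*The case $d=2$.* Interpolation between (B.2) and unitarity gives
$$\|e^{-it\Lambda}\|_{l^{4/3}\to l^4}\le C\langle t\rangle^{-3/8},$$
and the right side belongs to $L^3$. By (B.3) and Minkowski's inequality, $e^{-it\Lambda}$ maps $l^1$ into $L^{28/27}l_-$. By (B.6), it maps $l^2$ into $L^{28/13}l_-$. Interpolation at the midpoint shows that it maps $l^{4/3}$ into $L^{7/5}l_-$. This proves (4.3).

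Finally, consider the operator $f\mapsto\int_0^te^{-i(t-s)\Lambda}f(s)\,ds$. Put $r_0=25/23$ and $r_1=175/89<2$. Since $\langle t\rangle^{-3/4}\in L^{75/56}$ and $l_+\subset l^1$, (B.2) and Young's inequality show that the operator maps $L^{r_0}l_+$ into $L^{3/2}l^\infty$. By (B.5), it maps $L^{r_1}l_+$ into $L^\infty l^2$. As $1/r_0+1/r_1=10/7$, interpolation at the midpoint shows that it maps $L^{7/5}l_+$ into $L^3l^4$. This is (4.5). ∎
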